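# The Nash–Kuiper theorem beyond the exponent 1/3, and very weak solutions of quadratic Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\alpha_*>1/3$ such that every short immersion or embedding of a compact Riemannian surface in $\mathbb R^3$ is a uniform limit of isometric ones of class $C^{1,\alpha_*}$. Thus the Onsager exponent $1/3$ is not the threshold between flexibility and rigidity for isometric embeddings. The same construction shows that, in every dimension, very weak solutions of the real and of the complex $\sigma_2$ equation with a Hölder exponent above $1/3$ are dense in $C^0$. This includes the Monge–Ampère equations in $\mathbb R^2$ and $\mathbb C^2$.

## 1. Introduction

### Isometric embeddings

Write $\mathsf g[X]=\nabla X^T\nabla X$ for the metric induced by a map $X$. An immersion of $(\Sigma,g)$ is *short* if $\mathsf g[X]\le g$. Nash and Kuiper [Na, Ku] showed that short immersions of a surface in $\mathbb R^3$ are uniform limits of $C^1$ isometric immersions. Borisov [Bo] showed that $C^{1,\alpha}$ isometric embeddings of the round sphere are rigid for $\alpha>2/3$; see also [CDS]. The central problem is to locate the threshold between these behaviours.

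Flexibility was proved for $\alpha<1/7$ by Conti, De Lellis and Székelyhidi [CDS], following Borisov. De Lellis, Inauen and Székelyhidi [DIS] reached $\alpha<1/5$, and Cao and Székelyhidi [CS2] extended this to closed surfaces. The best known range is $\alpha<1/3$, due to Cao, Hirsch and Inauen [CHI2]; see the recent account in [IL].

Two values have been proposed for the threshold. One is $1/2$ [Gr, DI, CI]. The other is $1/3$, by analogy with Onsager's conjecture; see the introductions of [CHI2, In]. In particular, [CHI2] suggests that $1/3$ may be optimal for flexibility in codimension one. We show that it is not.

**Theorem A.** *There is an absolute constant $\alpha_*>1/3$ with the following property. Let $(\Sigma,g)$ be a smooth compact Riemannian surface, with or without boundary, and let $X:\Sigma\to\mathbb R^3$ be a short $C^1$ immersion. For every $\varepsilon>0$ there is an isometric immersion $\tilde X\in C^{1,\alpha_*}(\Sigma;\mathbb R^3)$ with $\|\tilde X-X\|_{C^0}<\varepsilon$. If $X$ is an embedding, $\tilde X$ can be chosen to be an embedding.*

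For example, the unit sphere and every flat torus have $C^{1,\alpha_*}$ isometric embeddings into arbitrarily small balls of $\mathbb R^3$.

### Quadratic Hessian equations

Let $\Omega\subset\mathbb C^n$ be open. A real function $u\in W^{1,2}_{\rm loc}(\Omega)$ is a *very weak solution* of $\sigma_2(u_{j\bar k})=f$ if

$$-\frac12\int\sum_{j,k}\big(\psi_{j\bar j}\,u_ku_{\bar k}-\psi_{j\bar k}\,u_ku_{\bar j}\big)=\int f\psi\qquad\text{for all }\psi\in C_c^\infty(\Omega).$$

Very weak solutions of $\sigma_2(\nabla^2u)=f$ in $\mathbb R^n$ are defined by the same formula without bars.

In $\mathbb R^2$, density of $C^{1,\alpha}$ very weak solutions in $C^0$ was proved for $\alpha<1/7$ by Lewicka and Pakzad [LP], for $\alpha<1/5$ by Cao and Székelyhidi [CS1], and for $\alpha<1/3$ by Cao, Hirsch and Inauen [CHI1]. In $\mathbb R^n$, Li and Qiu [LQ] obtained $\alpha<1/(1+n+n^2)$. Dinew and Myga [DM] obtained $\alpha<1/(1+2n)$ in both $\mathbb R^n$ and $\mathbb C^n$. Inauen [In] notes that his method, which has exponent $1/(2n-1)$, also applies in the very weak Monge–Ampère setting. All of these exponents tend to zero as $n\to\infty$.

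**Theorem B.** *For every $n\ge2$ there is $\alpha_n>1/3$ with the following property. Let $\Omega$ be a bounded open subset of $\mathbb R^n$ or $\mathbb C^n$, of real dimension $d$. Let $f\in L^p(\Omega)$ with $p>d/2$, and let*

$$0<\alpha\le\min\Big\{\alpha_n,\ 1-\frac d{2p}\Big\}.$$

*Then the very weak solutions $u\in C^{1,\alpha}(\overline\Omega)$ of the real, respectively complex, equation $\sigma_2=f$ are dense in $C^0(\overline\Omega)$. In particular, one can take $\alpha>1/3$ whenever $p>3d/4$.*

The gain over $1/3$ given by our proof is very small, and we do not compute it. The exact threshold, and in particular whether it is $1/2$, remains open.

### The idea

This subsection is only motivation. A $C^{1,\alpha}$ solution smoothed at scale $\ell$ has metric defect of size $\ell^{2\alpha}$ and Hessian of size $\ell^{\alpha-1}$. To pass $1/3$, one must therefore make the *product* of defect and Hessian decrease along the iteration.

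Consider a corrugation of frequency $\Lambda$ that removes a defect $s\,dx_1^2$. Let $p$ be the normal curvature of its crests, the lines $x_1=\text{const}$. The corrugation has Hessian of size $\sqrt s\,\Lambda$ and leaves an error of size $\sqrt s\,|p|/\Lambda$. The product is $s|p|$, whatever $\Lambda$ is. This is the barrier at $1/3$.

We make $sp$ small by first adding a slightly tilted corrugation which turns the future crests into polygons. On the sides of the polygons, $p$ vanishes. The same corrugation redistributes the defect so that $s$ nearly vanishes at the corners. The corners must then be rounded by a convex function $F>0$ whose slope changes by a fixed amount while $FF''$ stays small. Such functions exist because $\int_0^1dy/y=\infty$.

The result is Proposition 6, in which the product of error and Hessian is arbitrarily small. Both theorems follow by iterating it with one fixed ratio of scales.

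### Borrowed tools

We use the commutator estimate of [CDS] and Günther's device against loss of derivatives [Gü]. We work modulo the kernel of the linearized curvature operator as in [CS1, DM], and absorb oscillatory errors into a remaining rank-one defect as in [CHI1, CHI2]. Formulating the stage with an arbitrary symmetric field in place of a Hessian, so that it applies to immersions, is also the approach of [IL]. The cutoffs in Section 6 are in the spirit of [CS2]. The dyadic profile in Step 3 of Proposition 6 resembles the wrinkling cascades of thin-film theory [JS].

## 2. Preliminaries

The norm $\|\cdot\|_k$ is the maximum of the sup norms of the derivatives of order at most $k$, with operator norms on tensors. Let $\mathbb S$ be the space of real symmetric $d\times d$ matrices. Write $v^{\otimes2}=v\otimes v$ and $v\odot w=\operatorname{sym}(v\otimes w)$.

### The algebra

Let $e$ be the first coordinate vector of $\mathbb R^d$. We treat two cases together.

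* **Real case**, $d=n$. Put $B(S,S')=\operatorname{tr}S\operatorname{tr}S'-\operatorname{tr}(SS')$ and $V=e^\perp$.
* **Complex case**, $d=2n$ and $z_j=x_j+ix_{n+j}$. For $S\in\mathbb S$, extended complex bilinearly, define the Hermitian matrix $S^{\mathbb C}_{jk}=S(e_j-ie_{n+j},e_k+ie_{n+k})$. Thus $(\nabla^2u)^{\mathbb C}=4(u_{j\bar k})$. Define $B$ by the same formula applied to $S^{\mathbb C}$ and $S'^{\mathbb C}$, and put $V=\{z_1=0\}$.

Let $\nu=\dim_{\mathbb R}V\ge1$. In both cases

$$B(\xi^{\otimes2},\xi^{\otimes2})=0,\qquad B(e^{\otimes2},\nabla^2u)=\Delta_Vu,\qquad B(I,\nabla^2u)=\nu\Delta u,$$

where $\Delta_V$ is the Laplacian along $V$. Polarizing the first identity gives

$$B(\xi^{\otimes2},\xi\odot\xi')=0,\qquad 2B(\xi\odot\xi',\xi\odot\xi')=-B(\xi^{\otimes2},\xi'^{\otimes2}).\tag{1}$$

For $R:\mathbb R^d\to\mathbb S$ let $\mathcal LR=\sum_{i,j}\partial_i\partial_jB(e_i\odot e_j,R)$. Then

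$$\begin{gathered}\mathcal L(\operatorname{sym}\nabla\omega)=0,\qquad \mathcal L\big((\nabla u)^{\otimes2}\big)=-B(\nabla^2u,\nabla^2u),\\ \mathcal L(s\,e^{\otimes2})=\Delta_Vs,\qquad \mathcal L(sI)=\nu\Delta s.\end{gathered}\tag{2}$$

The first two identities follow from (1) by comparing symbols. The very weak equation is $-\frac12\mathcal L((\nabla u)^{\otimes2})=f$ in the real case. In the complex case it is the same equation with $16f$ in place of $f$.

### Null fields

Let $\mathcal N$ be the space of bounded continuous $K:\mathbb R^d\to\mathbb S$ such that $\mathcal LK=0$ and $\widehat K$ vanishes on the open unit ball. Write $R\equiv R'$ if $R-R'\in\mathcal N$.

Fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $E=V$ or $E=\mathbb R^d$, let $\xi_E$ be the projection of $\xi$ to $E$. Let $P_E$ and $G_E$ be the Fourier multipliers with symbols

$$\chi(|\xi_E|)\qquad\text{and}\qquad-\frac{1-\chi(|\xi_E|)}{|\xi_E|^2}.$$

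We drop the subscript when $E=\mathbb R^d$. Both operators are convolutions along $E$ with integrable kernels, so they are bounded on all $C^k$ and Hölder spaces. The kernel of $P_E$ is a Schwartz function, and $\Delta_EG_E=1-P_E$. By the interior Schauder estimates, $G:C^{k,1/2}\to C^{k+2,1/2}$ is bounded.

By (2), every $R$ with $\|R\|_2<\infty$ satisfies

$$R\equiv P_VR+(G_V\mathcal LR)\,e^{\otimes2},\tag{3}$$

$$R\equiv PR+\nu^{-1}(G\mathcal LR)\,I.\tag{4}$$

**Lemma 1.** *Let $d=2$ and let $K\in\mathcal N$ with $\|K\|_3<\infty$. Then $K=2\operatorname{sym}\nabla\omega$ for some $\omega$ with $\|\omega\|_2\le C\|K\|_3$.*

*Proof.* In the plane,

$$2\operatorname{sym}\nabla\operatorname{div}K-\nabla^2\operatorname{tr}K=\Delta K-(\mathcal LK)I.$$

Let $G'$ have symbol $-(1-\chi(4|\xi|))/|\xi|^2$. Its kernel is integrable, and $G'\Delta K=K$. Take $\omega=G'(\operatorname{div}K-\frac12\nabla\operatorname{tr}K)$. ∎

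### Oscillating functions

A *profile* is a function $A(x,\theta)$ on $\mathbb R^d\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Its norms involve all variables, and $\langle A\rangle$ is its mean in $\theta$. If $\langle A\rangle=0$, then $\partial_\theta^{-1}A$ is the primitive with mean zero. For $\zeta\in\mathbb R^d$ put

$$A^\zeta(x)=A(x,\zeta\cdot x),\qquad\nabla_\zeta=\nabla_x+\zeta\,\partial_\theta.$$

Let $\mathcal L_\zeta$ be $\mathcal L$ with $\nabla$ replaced by $\nabla_\zeta$. Then $\nabla(A^\zeta)=(\nabla_\zeta A)^\zeta$ and $\mathcal L(Z^\zeta)=(\mathcal L_\zeta Z)^\zeta$. Both operators commute with $\langle\cdot\rangle$, and the first two identities of (2) hold for them.

**Lemma 2.** *If $\langle A\rangle=0$ and $N=|\zeta_E|\ge1$, then*

$$\|P_EA^\zeta\|_0\le C_kN^{-k}\|A\|_k,\qquad\big\|G_EA^\zeta-N^{-2}(\partial_\theta^{-2}A)^\zeta\big\|_0\le CN^{-3}\|A\|_6.$$

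*Proof.* Let $\partial$ be the $x$-derivative in the direction $\zeta_E/N$. Then

$$A^\zeta=N^{-1}\partial\big[(\partial_\theta^{-1}A)^\zeta\big]-N^{-1}(\partial\,\partial_\theta^{-1}A)^\zeta.$$

Use this identity $k$ times, moving the outer derivatives onto the kernel of $P_E$. This gives the first bound.

For the second, put

$$SA=-N^{-2}\big(2\zeta_E\cdot\nabla_x\partial_\theta^{-1}A+\Delta_E\partial_\theta^{-2}A\big),$$

so that $\|SA\|_j\le CN^{-1}\|A\|_{j+2}$. The profile $Y=N^{-2}\partial_\theta^{-2}(A+SA+S^2A)$ satisfies $\Delta_E(Y^\zeta)=A^\zeta-(S^3A)^\zeta$. Hence

$$G_EA^\zeta=Y^\zeta-P_EY^\zeta+G_E(S^3A)^\zeta.$$

Applying the first bound with $k=1$ to $P_EY^\zeta$ finishes the proof. ∎

For a field $h:\mathbb R^d\to\mathbb S$ and a function $\varphi$, define

$$\mathcal M_h(\varphi)=(\nabla\varphi)^{\otimes2}-2\varphi h,\qquad h_\varphi=h+\nabla^2\varphi.$$

To leading order, $\mathcal M_h(\varphi)$ is the change of metric when a surface with second fundamental form $h$ is displaced by $\varphi$ along its normal.

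**Lemma 3.** *Let $A$ be a scalar profile with $\langle A\rangle=0$, and let $|\zeta|\ge1$. Then*

$$\mathcal M_h(\varphi+A^\zeta)=\mathcal M_h(\varphi)+\big\langle(\nabla_\zeta A)^{\otimes2}\big\rangle+Z^\zeta,$$

*where the profile*

$$Z=(\nabla_\zeta A)^{\otimes2}-\big\langle(\nabla_\zeta A)^{\otimes2}\big\rangle+2\nabla\varphi\odot\nabla_\zeta A-2Ah$$

*has mean zero and satisfies*

$$\big\|\mathcal L_\zeta Z+2B(\zeta^{\otimes2},h_\varphi)A_{\theta\theta}\big\|_6\le C\big(|\zeta|\,\|A\|_8\|h_\varphi\|_8+|\zeta|^2\|A\|_8^2\big).$$

*Proof.* Only the estimate needs proof. We have

$$2\nabla\varphi\odot\nabla_\zeta A-2Ah=2\operatorname{sym}\nabla_\zeta(A\nabla\varphi)-2Ah_\varphi.$$

So (2) gives

$$\mathcal L_\zeta Z=-2\mathcal L_\zeta(Ah_\varphi)-\mathcal B+\langle\mathcal B\rangle,\qquad\mathcal B=B(\nabla_\zeta^2A,\nabla_\zeta^2A).$$

The part of $\mathcal L_\zeta(Ah_\varphi)$ that is quadratic in $\zeta$ is $B(\zeta^{\otimes2},h_\varphi)A_{\theta\theta}$. Moreover,

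$$\nabla_\zeta^2A=A_{\theta\theta}\,\zeta^{\otimes2}+2\zeta\odot\nabla_xA_\theta+\nabla_x^2A,$$

so the terms of $\mathcal B$ of degree four and three in $\zeta$ vanish by (1). ∎

## 3. Two constructions

The first lemma reduces the defect *exactly* to a multiple of $e^{\otimes2}$, at bounded cost.

**Lemma 4.** *There are a constant $c_0\in(0,1)$, a constant positive definite matrix $H$, and a map $(h,D)\mapsto(\varphi,s)$, defined for $\mathbb S$-valued fields with $\|h\|_{110},\|D\|_{110}\le2c_0$, such that*

$$H+D-\mathcal M_h(\varphi)\equiv s\,e^{\otimes2},\qquad s\ge1.$$

*For $k\in\{110,120\}$ and $\|h\|_k,\|D\|_k\le2c_0$, the pair $(\varphi,s)$ is uniformly bounded in $C^{k-1}\times C^{k-4}$. In this space it is a uniformly Lipschitz function of $D\in C^k$.*

*Proof.* Choose $\xi_1,\dots,\xi_{d_*}$, where $d_*=d(d+1)/2$, with two properties:

* the matrices $\xi_j^{\otimes2}$ form a basis of $\mathbb S$;
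* the projections to $V$ of all $2\xi_j$ and all $\xi_j\pm\xi_l$ with $j\ne l$ have length at least $7$.

A large multiple of a generic choice works. Put $H_0=\sum_j\xi_j^{\otimes2}$. Let $T:\mathbb S\to\mathbb R^{d_*}$ be the inverse of $b\mapsto2\sum_jb_j\xi_j^{\otimes2}$. For $b:\mathbb R^d\to\mathbb R^{d_*}$ define

$$\begin{aligned}\varphi_b&=\sqrt2\sum_j(1+b_j)\cos(\xi_j\cdot x),\\ Q(b_j)&=P\big[(\nabla b_j)^{\otimes2}\big]-\nu^{-1}G\big[B(\nabla^2b_j,\nabla^2b_j)\big]I,\\ R(b)&=D+2\varphi_bh-\sum_j\big(b_j^2\,\xi_j^{\otimes2}+Q(b_j)\big).\end{aligned}$$

By (2) and (4), $Q(b_j)\equiv(\nabla b_j)^{\otimes2}$. By the Schauder bound for $G$, $Q$ is a bounded quadratic map from $C^{k-1,1/2}$ to itself. This is Günther's device.

Consider the map $b\mapsto TP_VR(b)$ on the ball of radius $\varrho\le1$ in $C^{k-1,1/2}$. Its values have norm at most $C(c_0+\varrho^2)$, and its Lipschitz constant is at most $C(c_0+\varrho)$. Take $\varrho$ small and $c_0=\varrho^2$. For both values of $k$, the map is then a contraction of the ball with constant $1/2$. Its fixed point $b$ is the limit of the iterates of $0$, so it does not depend on $k$. It depends on $D$ in a Lipschitz way.

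Expanding the square gives

$$\mathcal M_h(\varphi_b)=\sum_j\big((1+b_j)^2\xi_j^{\otimes2}+(\nabla b_j)^{\otimes2}\big)+Z_b-2\varphi_bh.$$

Each term of $Z_b$ is a product of two of the factors $1+b_j$, $\nabla b_j$ with a wave of frequency $2\xi_j$ or $\xi_j\pm\xi_l$, $j\ne l$. Since $b$ is in the range of $P_V$, its spectrum lies in $\{|\xi_V|\le2\}$. So the spectrum of $Z_b$ lies in $\{|\xi_V|\ge3\}$, and $P_VZ_b=0$.

The fixed point equation says $2\sum_jb_j\xi_j^{\otimes2}=P_VR(b)$. Using (3), we obtain

$$H_0+D-\mathcal M_h(\varphi_b)\equiv(1-P_V)\big(R(b)-Z_b\big)\equiv s'e^{\otimes2},\qquad s'=G_V\mathcal L\big(R(b)-Z_b\big).$$

The function $s'$ is bounded in $C^{k-4}$ and is Lipschitz in $D$. Choose a constant $M_0$ with $M_0\ge1+\|s'\|_0$ for all admissible data. Put $\varphi=\varphi_b$, $s=s'+M_0$ and $H=H_0+M_0e^{\otimes2}$. ∎

The second lemma is the heart of the paper. In its application, $\sigma$ will be the new defect and $p+\mathcal W_{\theta\theta}$ the new curvature of the crests.

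**Lemma 5.** *For all $M\ge1$ and $\epsilon>0$ there are $\kappa\ge1$ and a smooth function $\mathcal W(p,s,\theta)$ on $[-M,M]\times[1,M]\times\mathbb T$, with $\langle\mathcal W\rangle=0$, such that*

$$\sigma:=s-\kappa^2\langle\mathcal W_\theta^2\rangle+2\kappa^2p\,\mathcal W$$

*satisfies*

$$\sigma>0,\qquad|\sigma\,(p+\mathcal W_{\theta\theta})|\le\epsilon.$$

*Proof.* In this proof $C$ is an absolute constant.

*A rounded corner.* Fix a smooth function $\psi$ with $0\le\psi'\le2$ that vanishes exactly on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. For $\tau\in(0,1)$ let $F:\mathbb R\to(0,\infty)$ solve

$$F'=\psi\big(\tau\log(F/\tau)\big),\qquad F(\tau)=\tau.$$

Then $0<F'\le1$ and $F(z)=z$ for $z\ge\tau$. Also $F(z)\to\tau e^{-1/\tau}$ as $z\to-\infty$. Differentiating the equation gives $FF''=\tau\psi'\psi$. Since $F'=1$ wherever $F\ge\tau$, we get

$$0\le FF''\le2\tau,\qquad0\le F(1-F')\le\tau.\tag{5}$$

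*Parabolic arches.* Fix a smooth function $\Psi$ on $\mathbb T$ with $\Psi=\theta^2/2$ for $|\theta|\le2$ and $\Psi\ge2$ for $2\le|\theta|\le\pi$. For $t\in\mathbb R$ put

$$\Gamma_t(\theta)=F(t-\Psi(\theta))>0,\qquad J(t)=\big\langle2\Gamma_t+(\Gamma_t')^2\big\rangle.$$

Since $F'>0$ and $F''\ge0$, we have $J'>0$. So $J$ is a diffeomorphism from $\mathbb R$ onto $(2\tau e^{-1/\tau},\infty)$. With $F$ and its derivatives evaluated at $t-\Psi$,

$$\Gamma_t(1+\Gamma_t'')=F\,(1-F'\Psi'')+FF''(\Psi')^2.$$

Suppose $t\le2$. Where $|\theta|\le2$ we have $\Psi''=1$, and elsewhere $F(t-\Psi)\le\tau$. So (5) gives

$$|\Gamma_t(1+\Gamma_t'')|\le C\tau\qquad(t\le2).\tag{6}$$

Suppose $t\ge2$. Then $\Gamma_t\le t$ everywhere, and $\Gamma_t\ge t/2$ for $|\theta|\le1$. Hence

$$J(t)\ge t/\pi,\qquad|\Gamma_t(1+\Gamma_t'')|\le Ct\le CJ(t)\qquad(t\ge2).\tag{7}$$

*The profile.* Assume $2\tau<(\kappa M)^{-2}$. For $p\ne0$, define $t=t(p,s)$ and $\mathcal W$ by

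$$\kappa^2p^2J(t)=s,\qquad\mathcal W=p\,\big(\Gamma_t-\langle\Gamma_t\rangle\big).$$

For small $|p|$ we have $t\ge1+\max\Psi$, and then $\mathcal W=p(\langle\Psi\rangle-\Psi)$. So $\mathcal W$ extends smoothly to $p=0$, where $\sigma=s$ and $p+\mathcal W_{\theta\theta}=0$.

For $p\ne0$, the definition of $t$ gives

$$\sigma=2\kappa^2p^2\Gamma_t>0,\qquad\sigma\,(p+\mathcal W_{\theta\theta})=2\kappa^2p^3\,\Gamma_t(1+\Gamma_t'').$$

If $t\ge2$, then (7) bounds the last expression in absolute value by $C|p|s$. It also gives $\kappa^2p^2=s/J(t)\le CM$, so the bound is at most $CM^{3/2}/\kappa$. If $t\le2$, then (6) gives the bound $C\kappa^2M^3\tau$. Choose first $\kappa$ large and then $\tau$ small. ∎

## 4. Making the product of error and Hessian small

It is essential below that $H$ and $c_0$, which come from Lemma 4, do not depend on $\eta$.

**Proposition 6.** *For every $\eta\in(0,1)$ there are constants $L\ge16$ and $C_\eta$ with the following property. If $\|h\|_{120},\|D\|_{120}\le c_0$, then there are a function $\varphi$ and a field $K\in\mathcal N$ such that*

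$$\|\varphi\|_2\le L,\qquad\|H+D-\mathcal M_h(\varphi)-K\|_0\le\frac\eta L,\qquad\|K\|_3\le C_\eta.$$

*Proof.* Put $\epsilon=\eta/100$, and let $N$ be a large parameter. Constants, including those in $O(\cdot)$, may depend on $\eta$ but not on $N$, $h$ or $D$.

**Step 1: reduction to one direction.** Let $(\varphi_0,s_0)$ be given by Lemma 4 for $(h,D)$, and put $p_0=B(e^{\otimes2},h_{\varphi_0})$. There is $M$, independent of the data, with $|p_0|\le M$ and $1\le s_0\le M$. Take $\kappa,\mathcal W,\sigma$ from Lemma 5. Fix a unit vector $e'\in V$ and set

$$W(x,\theta)=\mathcal W(p_0(x),s_0(x),\theta),\qquad A=N^{-2}W,\qquad\zeta=\kappa N^2e+Ne'.$$

Then $\|W\|_{116}\le C$, $|\zeta_V|=N$, and

$$\nabla_\zeta A=\kappa W_\theta\,e+N^{-1}W_\theta\,e'+N^{-2}\nabla_xW.$$

Therefore

$$\big\langle(\nabla_\zeta A)^{\otimes2}\big\rangle=\kappa^2\langle W_\theta^2\rangle\,e^{\otimes2}+R_N,\qquad\|R_N\|_{110}\le C/N.$$

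We compensate for $R_N$ in advance. Keeping $W$ fixed, apply Lemma 4 to $(h,D-R_N)$, which is admissible for large $N$. We obtain $(\varphi_1,s_1)$ with

$$H+D-R_N-\mathcal M_h(\varphi_1)\equiv s_1e^{\otimes2},\qquad\|\varphi_1-\varphi_0\|_{109}+\|s_1-s_0\|_{106}\le C/N.\tag{8}$$

**Step 2: straightening the crests.** Put $\varphi_2=\varphi_1+A^\zeta$. Let $Z$ be the profile of Lemma 3 for $(\varphi_1,A,\zeta)$. Its formula shows that $\|Z\|_{104}\le C$. By (8), Lemma 3 and (3),

$$H+D-\mathcal M_h(\varphi_2)\equiv s_2\,e^{\otimes2}-P_VZ^\zeta,\qquad s_2:=s_1-\kappa^2\langle W_\theta^2\rangle-G_V\mathcal L(Z^\zeta).\tag{9}$$

By Lemma 2,

$$\|P_VZ^\zeta\|_0\le CN^{-104}.\tag{10}$$

By (8), $B(\zeta^{\otimes2},h_{\varphi_1})=\kappa^2N^4p_0+O(N^3)$ in $C^6$. Since $|\zeta|\,\|A\|_8\le C$, Lemma 3 gives

$$\big\|\mathcal L_\zeta Z+2\kappa^2N^2p_0W_{\theta\theta}\big\|_6\le CN.$$

Lemma 2 then yields $G_V\mathcal L(Z^\zeta)=-2\kappa^2p_0W^\zeta+O(1/N)$. Hence

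$$s_2(x)=\sigma\big(p_0(x),s_0(x),\zeta\cdot x\big)+O(1/N).$$

We also have

$$p_2:=B(e^{\otimes2},h_{\varphi_2})=B(e^{\otimes2},h_{\varphi_1})+\Delta_V(A^\zeta)=p_0+(W_{\theta\theta})^\zeta+O(1/N).$$

The function $\sigma$ is positive and continuous on a compact set. By Lemma 5, there are therefore constants $0<s_-<s_+$, depending only on $\eta$, such that for large $N$

$$s_-\le s_2\le s_+,\qquad|s_2\,p_2|\le2\epsilon.\tag{11}$$

Since $|\zeta|\le CN^2$, the definitions also give the crude bounds

$$\|s_2\|_j\le CN^{2j+4}\le CN^{6j}\quad(1\le j\le8),\qquad\|\varphi_2\|_j\le CN^{2j-2}\quad(1\le j\le10).\tag{12}$$

**Step 3: the last corrugation.** The ratio $s_+/s_-$ is very large, so we adapt the frequency to the local size of $s_2$. Choose $\beta\in C_c^\infty((\frac14,4))$ with $\sum_{j\in\mathbb Z}\beta(4^jt)^2=1$ for $t>0$. For $s\in[s_-,s_+]$ put

$$\mathcal U(s,\theta)=\sqrt{2s}\,\sum_{j\ge0}\beta(4^js/s_+)\,2^{-j}\sin(2^j\theta).$$

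At most two terms are nonzero. For these, $2^{-j}$ lies between $\frac12\sqrt{s/s_+}$ and $2\sqrt{s/s_+}$. Together with orthogonality, this gives

$$\langle\mathcal U_\theta^2\rangle=s,\qquad|\mathcal U|\le\frac{4s}{\sqrt{s_+}},\qquad|\mathcal U_{\theta\theta}|\le4\sqrt{s_+}.\tag{13}$$

Let $U(x,\theta)=\mathcal U(s_2(x),\theta)$. By (12) and the chain rule, $\|U\|_j\le CN^{6j}$ for $0\le j\le8$. Set

$$\Lambda=N^{100},\qquad\tilde\zeta=\Lambda e,\qquad\tilde A=\Lambda^{-1}U,\qquad\varphi=\varphi_2+\tilde A^{\tilde\zeta}.$$

By (12) and (13), for large $N$,

$$\|\varphi\|_2\le4\sqrt{s_+}\,\Lambda+CN^{12}\le L:=5\sqrt{s_+}\,\Lambda.$$

Since $U$ is odd in $\theta$, we have $\langle U_\theta\nabla_xU\rangle=0$. Thus

$$\big\langle(\nabla_{\tilde\zeta}\tilde A)^{\otimes2}\big\rangle=s_2\,e^{\otimes2}+O(\Lambda^{-2}N^{12}).\tag{14}$$

Let $\tilde Z$ be the profile of Lemma 3 for $(\varphi_2,\tilde A,\tilde\zeta)$. That lemma and (12) give

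$$\|\tilde Z\|_2+\|p_2U_{\theta\theta}\|_6+\big\|\mathcal L_{\tilde\zeta}\tilde Z+2\Lambda p_2U_{\theta\theta}\big\|_6\le CN^{96}.$$

By (4), and by Lemma 2 with $E=\mathbb R^d$,

$$\tilde Z^{\tilde\zeta}\equiv P\tilde Z^{\tilde\zeta}+\nu^{-1}\big(G\mathcal L\tilde Z^{\tilde\zeta}\big)I=-\frac{2}{\nu\Lambda}\,p_2U^{\tilde\zeta}\,I+O(\Lambda^{-2}N^{96}).$$

Combining this with Lemma 3, (9), (10) and (14), we find

$$H+D-\mathcal M_h(\varphi)\equiv\frac2{\nu\Lambda}\,p_2U^{\tilde\zeta}\,I+O(\Lambda^{-1}N^{-4}).$$

By (11) and (13), $|p_2U|\le8\epsilon/\sqrt{s_+}$. Now fix $N$ large, depending only on $\eta$, and such that $L\ge16$. Then there is $K_0\in\mathcal N$ with

$$\|H+D-\mathcal M_h(\varphi)-K_0\|_0\le\frac{17\epsilon}{\sqrt{s_+}\,\Lambda}=\frac{85\epsilon}L.$$

Finally, $\|H+D-\mathcal M_h(\varphi)\|_1\le CL^2$. Let $K$ be the mollification of $K_0$ at scale $\delta$. Then $K\in\mathcal N$, and replacing $K_0$ by $K$ increases the error bound by at most $CL^2\delta$. Choose $\delta=\delta(\eta)$ so that this is at most $15\epsilon/L$. Then $\|K\|_3\le C_\eta$. ∎

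### Parameters for the iterations

Fix a standard radial mollifier supported in the unit ball, and denote convolution with it by a bar. Suppose a continuous matrix field $F$ satisfies $|F-F(y)|\le\delta$ on $B_1(y)$. Then, at the point $y$,

$$|\bar F-F|\le\delta,\qquad|\nabla^{j+1}\bar F|\le C_j\delta,\qquad\big|\nabla^j\big(\overline{F^TF}-\bar F^T\bar F\big)\big|\le C_j\delta^2\qquad(j\ge0).\tag{15}$$

Indeed, none of these expressions changes when the constant $F(y)$ is subtracted from $F$. This is the commutator estimate of [CDS].

Fix $C_*\ge1$ at least twice as large as the constants for $j\le120$ in (15) and in the bound $\|\nabla^j\bar R\|_0\le C_j\|R\|_0$. Put

$$c=\frac{c_0}{10C_*},\qquad\eta=\frac{c^2}{48}.$$

Let $L$ be given by Proposition 6 for this $\eta$, and put $r=\sqrt{c/(6L)}\le\frac18$. Then

$$\frac{4\eta}L=\frac{cr^2}2,\qquad3L\cdot2r^3=cr.\tag{16}$$

Define $\alpha_0$ by $(2r^3)^{\alpha_0}=r$, that is,

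$$\alpha_0=\frac{\log(1/r)}{3\log(1/r)-\log2}\in\Big(\frac13,\frac38\Big].\tag{17}$$

We let $\alpha_n$ be the smaller of the values of $\alpha_0$ for $\mathbb R^n$ and $\mathbb C^n$. We let $\alpha_*$ be its value for $\mathbb R^2$.

We will use scales $a_q=a_0r^q$ and $\ell_q=\ell_0r^{q/\alpha}$, together with the following observation. Suppose continuous fields $F_q$, with $F_0$ bounded, satisfy

$$\|F_{q+1}-F_q\|_0\le Ca_q,\qquad|F_q(x)-F_q(x')|\le Ca_q\quad\text{for }|x-x'|\le\ell_q.\tag{18}$$

Then their limit $F$ is in $C^\alpha$. Indeed, for $\ell_{q+1}<|x-x'|\le\ell_q$ we get $|F(x)-F(x')|\le C'a_q\le C''|x-x'|^\alpha$.

## 5. Proof of Theorem B

In the complex case, replace $f$ by $16f$. We may assume $p<\infty$. Extend $f$ by zero, and let $\mathcal A$ be a suitable constant times its Newtonian potential times $I$, cut off outside a neighbourhood of $\overline\Omega$. By (2) and the Sobolev embedding,

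$$-\tfrac12\mathcal L\mathcal A=f\ \text{ in }\Omega,\qquad\mathcal A\in W^{2,p}(\mathbb R^d)\subset C^{2\alpha}(\mathbb R^d).$$

It suffices to approximate a given $u_0\in C_c^\infty(\mathbb R^d)$. We construct functions $u_q$ with $\|u_q\|_2<\infty$, and bounded continuous fields $K_q$ with $\mathcal LK_q=0$, such that

$$\|\mathcal A-(\nabla u_q)^{\otimes2}-K_q\|_0\le ca_q^2,\qquad\|\nabla^2u_q\|_0\le ca_q/\ell_q.\tag{19}$$

Take $K_0=0$ and $a_0$ large. Then (19) holds for $q=0$ and all small $\ell_0$. Since $\ell_q^\alpha/a_q$ does not depend on $q$, for small $\ell_0$ we also have

$$[\mathcal A]_{2\alpha}\,\ell_q^{2\alpha}\le\tfrac12cr^2a_q^2\qquad\text{for all }q.$$

Assume (19), and rescale:

$$z(y)=\frac{u_q(\ell_qy)}{a_q\ell_q},\qquad\mathcal A'(y)=\frac{\mathcal A(\ell_qy)}{a_q^2},\qquad K'(y)=\frac{K_q(\ell_qy)}{a_q^2}.$$

Put $h=\nabla^2\bar z$ and $D=\overline{\mathcal A'}-(\nabla\bar z)^{\otimes2}-\overline{K'}$. By (15) and (19), both have $C^{120}$ norm at most $C_*c\le c_0$. Take $\varphi$ and $K$ from Proposition 6, and set

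$$z^+=\bar z+\varphi,\qquad K^+=\overline{K'}+K-H-2\operatorname{sym}\nabla(\varphi\nabla\bar z).$$

Then $\mathcal LK^+=0$, and

$$\mathcal A'-(\nabla z^+)^{\otimes2}-K^+=\big(\mathcal A'-\overline{\mathcal A'}\big)+\big(H+D-\mathcal M_h(\varphi)-K\big).$$

By (16), the right side has norm at most $\frac12cr^2+\eta/L\le cr^2$. Since $\alpha\le\alpha_0$, we have $r^{1/\alpha}\le2r^3$. So (16) also gives

$$\|\nabla^2z^+\|_0\le c+L\le3L\le c\,r^{1-1/\alpha}.$$

Undoing the rescaling gives $u_{q+1}$ and $K_{q+1}$ satisfying (19).

Moreover, $\|z^+-z\|_1\le2L$. Hence

$$\|u_{q+1}-u_q\|_0\le2La_q\ell_q,\qquad\|\nabla u_{q+1}-\nabla u_q\|_0\le2La_q.$$

By (18), $u_q$ converges in $C^1$ to some $u\in C^{1,\alpha}(\mathbb R^d)$. We have $\|u-u_0\|_0\le4La_0\ell_0$, which is as small as we wish. Letting $q\to\infty$ in (19) gives $\mathcal L((\nabla u)^{\otimes2})=\mathcal L\mathcal A$ in distributions. So $u$ is a very weak solution in $\Omega$. ∎

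## 6. Proof of Theorem A

Now $d=2$ and $\alpha=\alpha_*$, so $\ell_q=\ell_0(2r^3)^q$. We first show how to add one compactly supported term to the metric without losing regularity.

**Proposition 7.** *For every $\gamma\ge1$ there are $a_\gamma,C_\gamma>0$ with the following property. Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. Let $X\in C^{1,\alpha}(\overline\Omega;\mathbb R^3)$ be such that $g_0=\mathsf g[X]$ is Lipschitz and $\gamma^{-1}I\le g_0\le\gamma I$. Let $\rho\in C_c^\infty(\Omega)$ satisfy $0\le\rho\le a_0$, where $0<a_0\le a_\gamma$. Then for every $\varepsilon>0$ there is $\tilde X\in C^{1,\alpha}(\overline\Omega;\mathbb R^3)$, equal to $X$ where $\rho=0$, with*

$$\mathsf g[\tilde X]=g_0+\rho^2H,\qquad\|\tilde X-X\|_0<\varepsilon,\qquad\|\nabla\tilde X-\nabla X\|_0\le C_\gamma a_0.$$

*Proof.* Constants in $O(\cdot)$ depend only on $\gamma$ and on the absolute constants fixed in Section 4. We take $a_\gamma$ small in terms of these. Afterwards we take $\ell_0$ small in terms of all the data.

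**Target metrics.** Fix a smooth $\Theta\ge0$ on $[0,\infty)$ such that $\Theta=0$ on $[0,\frac32]$, $\Theta^2\le t^2-1$ for $t\ge1$, and $\Theta^2=t^2-1$ for $t\ge2$. Put $\mu(t)=t^2-\Theta(t)^2$, so that $\min\{t^2,1\}\le\mu\le4$. Define

$$g_q=g_0+a_q^2\,\Theta(\rho/a_q)^2H=g_0+\rho^2H-a_q^2\,\mu(\rho/a_q)H.$$

This is consistent for $q=0$. The $g_q$ are uniformly Lipschitz and converge uniformly to $g_0+\rho^2H$. Moreover,

$$g_{q+1}-g_q=a_q^2\,m(\rho/a_q)^2H,\qquad m(t):=\sqrt{\mu(t)-r^2\mu(t/r)}.$$

For $t\le\frac32$ we have $m(t)=r\Theta(t/r)$. For $t\ge\frac12$ we have $m^2\ge\frac14-4r^2\ge\frac19$. So $m$ is smooth and constant for $t\ge2$, and

$$0\le m\le2,\qquad m=0\ \text{ on }[0,\tfrac32r],\qquad m\ge\tfrac13\ \text{ on }[\tfrac12,\infty).$$

**Induction.** Starting with $X_0=X$, we construct $C^1$ maps $X_q$ such that

* (i) $X_q=X$ on $\{\rho<a_q\}$;
* (ii) $\|\mathsf g[X_q]-g_q\|_0\le ca_q^2$;
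* (iii) $|\nabla X_q(x)-\nabla X_q(x')|\le ca_q$ whenever $|x-x'|\le\ell_q$.

These hold for $q=0$ if $\ell_0$ is small. Assume they hold for $q$, and write $a=a_q$. Pass to the variable $y=x/\ell_q$, and put

$$Y(y)=X_q(\ell_qy)/\ell_q,\qquad Y_0(y)=X(\ell_qy)/\ell_q,\qquad t(y)=\rho(\ell_qy)/a.$$

We regard the matrices $g_0,g_q,g_{q+1}$ as functions of $y$, and write $m=m(t(y))$.

We have $\ell_q/a_q^2\le\ell_0/a_0^2$ and $\ell_q^\alpha/a_q=\ell_0^\alpha/a_0$. So for small $\ell_0$, uniformly in $q$,

$$\begin{gathered}|\nabla^jt|\le a\quad(1\le j\le120),\qquad|\nabla g_q|\le a_0a^2,\\ |\nabla Y_0(y)-\nabla Y_0(y')|\le a_0a\quad\text{for }|y-y'|\le1.\end{gathered}\tag{20}$$

We may also assume that the $2$-neighbourhood of $\operatorname{supp}t$ lies in the rescaled domain. Mollified quantities are only needed on $\{t>0\}$.

**The data.** By (iii) and (15), $|\nabla\bar Y-\nabla Y|\le ca$. The derivatives of $\nabla\bar Y$ of orders $1$ to $121$ are at most $C_*ca$. In particular $\mathsf g[\bar Y]=g_0+O(a_0)$, so $\bar Y$ is an immersion.

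Let $\mathbf n$ be its unit normal, and put $T=\nabla\bar Y\,\mathsf g[\bar Y]^{-1}$. Both are smooth functions of $\nabla\bar Y$. So they are $O(1)$, and their derivatives of orders $1$ to $120$ are $O(a)$. Define

$$h^\circ=a^{-1}\,\mathbf n\cdot\nabla^2\bar Y,\qquad D^\circ=a^{-2}\big(\overline{g_q}-\mathsf g[\bar Y]\big).$$

By (ii), (iii) and (15), both have $C^{120}$ norm at most $C_*c+O(a_0)$.

If $t(y)\le\frac34$, then $t<1$ on $B_1(y)$. On this ball $Y=Y_0$ and $\mathsf g[Y]=g_0=g_q$. So (15), (20) and the symmetry of the mollifier give the better bounds

$$|h^\circ|+|D^\circ|=O(a_0),\qquad|\bar Y-Y|+|\nabla\bar Y-\nabla Y|=O(a_0a)\qquad\text{where }t\le\tfrac34.\tag{21}$$

Fix smooth functions $\chi_1,\chi_2$ with values in $[0,1]$ such that

* $\chi_1=0$ on $[0,\frac12]$ and $\chi_1=1$ on $[\frac34,\infty)$;
* $\chi_2=0$ on $[0,r]$ and $\chi_2=1$ on $[\frac54r,\infty)$.

Define, extending by zero to $\mathbb R^2$,

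$$h=\chi_1(t)\,h^\circ/m,\qquad D=\chi_1(t)\,D^\circ/m^2.$$

By (20), their $C^{120}$ norms are at most $9C_*c+O(a_0)\le c_0$. By (21),

$$h^\circ=mh+O(a_0),\qquad D^\circ=m^2D+O(a_0).\tag{22}$$

Proposition 6 and Lemma 1 give $\varphi$ and $\omega$ with $\|\varphi\|_2\le L$, $\|\omega\|_2=O(1)$, and

$$\|H+D-\mathcal M_h(\varphi)-2\operatorname{sym}\nabla\omega\|_0\le\eta/L.\tag{23}$$

**The new map.** Put

$$Y^+=Y+\chi_2(t)(\bar Y-Y)+\Xi,\qquad\Xi=am\varphi\,\mathbf n+a^2m^2\,T\omega,$$

and $X_{q+1}(x)=\ell_qY^+(x/\ell_q)$. Where $t\le r$ we have $Y^+=Y=Y_0$, which gives (i). We check (ii) on two overlapping regions.

*The region $t>\frac54r$.* Here $Y^+=\bar Y+\Xi$. We have

$$\nabla\bar Y^T\mathbf n=0,\qquad\nabla\bar Y^T\nabla\mathbf n=-ah^\circ,\qquad\nabla\bar Y^TT=I.$$

The first and second derivatives of $m$, $\mathbf n$ and $T$ are $O(a)$. Hence

$$\begin{gathered}\nabla\bar Y^T\nabla\Xi=-a^2m\varphi h^\circ+a^2m^2\nabla\omega+O(a^3),\\ \nabla^j\Xi=am\,\mathbf n\otimes\nabla^j\varphi+O(a^2)\qquad(j=1,2).\end{gathered}$$

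Using $\mathsf g[\bar Y]=\overline{g_q}-a^2D^\circ$, (20) and (22), we obtain

$$\mathsf g[Y^+]=g_q+a^2m^2\big(\mathcal M_h(\varphi)+2\operatorname{sym}\nabla\omega-D\big)+O(a_0a^2).$$

By (23) and (16),

$$\big|\mathsf g[Y^+]-g_{q+1}\big|\le a^2\big(4\eta/L+O(a_0)\big)\le cr^2a^2.$$

In this region we also have

$$|\nabla^2Y^+|\le a\big(C_*c+2L+O(a_0)\big)\le3La.\tag{24}$$

*The region $t<\frac32r$.* Here $\Xi=0$, $Y=Y_0$ and $g_{q+1}=g_0$. By (20) and (21),

$$\nabla Y^+=(1-\chi_2)\nabla Y+\chi_2\nabla\bar Y+O(a_0a^2)=\nabla Y_0+O(a_0a).\tag{25}$$

Consequently

$$\mathsf g[Y^+]=(1-\chi_2)\,\mathsf g[Y]+\chi_2\,\mathsf g[\bar Y]-\chi_2(1-\chi_2)\,\mathsf g[\bar Y-Y]+O(a_0a^2).$$

By (20) and (21) again, this equals $g_0+O(a_0a^2)$. So (ii) holds here too, for small $a_\gamma$.

To check (iii), let $|y-y'|\le2r^3$. By (20), the segment from $y$ to $y'$ lies in one of the two regions. In the first, (24) and (16) give

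$$|\nabla Y^+(y)-\nabla Y^+(y')|\le3La\cdot2r^3=cra.$$

In the second, (25) and (20) give the bound $O(a_0a)\le cra$. This completes the induction.

**Convergence.** By construction $\|Y^+-Y\|_1=O(a)$. Hence

$$\|X_{q+1}-X_q\|_0=O(a_q\ell_q),\qquad\|\nabla X_{q+1}-\nabla X_q\|_0=O(a_q).$$

By (iii) and (18), $X_q$ converges in $C^1$ to a map $\tilde X\in C^{1,\alpha}$. By (i), (ii) and the last two bounds, it has the required properties when $\ell_0$ is small. ∎

*Proof of Theorem A.* Multiply $X$ by a constant slightly less than $1$, and approximate the result in $C^1$. We may thus assume that $X$ is smooth and $g-\mathsf g[X]>0$. If $\Sigma$ has boundary, extend $g$ and $X$, with these properties, to a slightly larger compact surface $\Sigma'$ containing $\Sigma$ in its interior. Otherwise put $\Sigma'=\Sigma$. An embedding stays an embedding under these changes.

Near any point of $\Sigma$, choose a chart and three linearly independent constant positive definite matrices whose open positive cone contains the value of $g-\mathsf g[X]$ at that point. Nearby, $g-\mathsf g[X]$ is a combination of these matrices with smooth positive coefficients. Each of the three matrices becomes $H$ after a linear change of coordinates. A partition of unity of the form $\sum_i\phi_i^2=1$ therefore gives a finite sum

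$$g-\mathsf g[X]=\sum_j\rho_j^2H_j\qquad\text{on }\Sigma.$$

Here $\rho_j\ge0$ is smooth and compactly supported in a coordinate ellipse $\Omega_j$, whose closure lies in a larger chart in the interior of $\Sigma'$. The tensor $H_j$ has matrix $H$ in that chart.

Choose $\gamma$ such that, on each $\Omega_j$, all metrics between $\mathsf g[X]$ and $\mathsf g[X]+\sum_l\rho_l^2H_l$ lie between $\gamma^{-1}I$ and $\gamma I$. Choose $a_0\le a_\gamma$ with $C_\gamma a_0\le\frac14\gamma^{-1/2}$. Replace each $\rho_j$ by $k$ copies of $\rho_j/\sqrt k$, with $k$ so large that all amplitudes are at most $a_0$.

Now apply Proposition 7 to the terms one after another. After each application the map is $C^{1,\alpha_*}$ and induces a smooth metric, so the next application is allowed. After finitely many steps we obtain an isometric immersion of $\Sigma$ of class $C^{1,\alpha_*}$, as close to $X$ as we wish.

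It remains to show that each step $X\mapsto\tilde X$ can preserve injectivity. Choose $\delta>0$ such that, for every $x\in\operatorname{supp}\rho$, the ball $B_\delta(x)$ lies in the ellipse and $|\nabla X-\nabla X(x)|\le\frac14\gamma^{-1/2}$ on it. For $x'\in B_\delta(x)$ we then have, for every choice of $\varepsilon$,

$$|\tilde X(x')-\tilde X(x)|\ge\tfrac12\gamma^{-1/2}|x'-x|.$$

For $x\in\operatorname{supp}\rho$ and $x'\in\Sigma'\setminus B_\delta(x)$, the distance $|X(x')-X(x)|$ is bounded below by compactness. These pairs stay separated if $\varepsilon$ is small. Outside $\operatorname{supp}\rho$ the map is unchanged. So $\tilde X$ is an injective immersion of a compact surface, hence an embedding. ∎
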